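\documentclass[a4paper,12pt]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[hidelinks]{hyperref}

\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\op}{\mathrm{op}}

\newtheorem{thrm}{Theorem}[section]
\newtheorem{lemma}[thrm]{Lemma}
\newtheorem{prop}[thrm]{Proposition}
\newtheorem{cor}[thrm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thrm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Freely Complemented Subfactors of $L\F_n$ That Are Not Free Group Factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a non-amenable ICC group $\Gamma$ such that $L\Gamma * L\F_\infty\cong L\F_\infty$, while $L\Gamma$ has finite $1$-bounded entropy. Thus a non-amenable freely complemented subfactor of a free group factor need not be a free group factor. Using the isomorphism of the free group factors, we deduce that a generator MASA of $L\F_n$ has a continuum of pairwise non-isomorphic free complements, each of them a non-amenable, freely indecomposable II$_1$ factor. We also show that the Kurosh uniqueness theorem fails for free products of non-amenable, freely indecomposable II$_1$ factors, and that even the number of factors is not an invariant.
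\end{abstract}

\maketitle

\section{Introduction}

A von Neumann subalgebra $B$ of a II$_1$ factor $N$ is \textit{freely complemented}, or FC, if $N=B*Q$ for some non-trivial subalgebra $Q\subset N$, which is then called a \textit{free complement} of $B$. The basic examples are the generator MASAs of the free group factor $L\F_n$. Their maximal amenability \cite{P83} led Popa to ask which subalgebras of $L\F_n$ are FC (see \cite{BP23}, \cite{BDH24}). For groups the corresponding picture is simple. A free factor of a free group is free, and by Kurosh's theorem the non-cyclic terms in a decomposition of a group into freely indecomposable factors are unique.

Several constructions of free complements in $L\F_n$ are now available. $(a)$ Boschert, Davis and Hiatt \cite{BDH24} showed that a MASA reassembled from corners of the generator MASAs is FC, with a free product of abelian algebras as its complement. $(b)$ Shlyakhtenko \cite{S26a} found an abelian free complement for the commutator MASA of $L\F_2$. $(c)$ OpenAI \cite{OAI26} proved that the interpolated free group factors $L\F_r$, $1<r\leq\infty$, are all isomorphic (see also \cite{S26b}). All the algebras produced in these ways are amenable or are free group factors. There are also Kurosh-type uniqueness theorems for many classes of non-amenable II$_1$ factors (\cite{O06}, \cite{IPP08}, \cite{Pe09}, \cite{HU16}). It is therefore natural to expect that a non-amenable FC subfactor of $L\F_n$ is a free group factor, and that uniqueness holds for all non-amenable, freely indecomposable factors.

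We show that both expectations are false. Below, $h$ denotes the $1$-bounded entropy of \cite{J07}, \cite{H18}, an isomorphism invariant which is infinite for the free group factors.

\begin{thrm}\label{thmA}
There is a countable non-amenable ICC group $\Gamma$ such that $M=L\Gamma$ satisfies
\[
M*L\F_\infty\cong L\F_\infty\qquad\text{and}\qquad 0<h(M)<\infty .
\]
In particular, $M$ is a non-amenable FC subfactor of $L\F_\infty$ that is not isomorphic to a free group factor.
\end{thrm}

The proof does not use the isomorphism theorem of \cite{OAI26}, but it starts from the main idea of that paper: a trace preserving flow which hardly moves the generators can multiply a long word by a free unitary. Flows of this type go back to \cite{V02}, and \cite{S26b} isolates the resulting approximation property. In those arguments the word may be taken as long as one likes. Here it may not, because long words create entropy.

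Our group is an increasing union. Its $j$-th term has generators which commute with a large finite group, so that they contribute a total of only $O(2^{-j})$ to the dimension of the microstate spaces. The entropy of the union is finite if the earlier generators are words of length $\exp(O(2^j))$ in these. To obtain a free complement, on the other hand, each new word must be longer than the product of all the earlier lengths. The two requirements are only just compatible. We have to remove almost half of the generators at each stage, and we need estimates in which the error and the growth are governed by exactly reciprocal powers of the length. This is the content of Section 2.

Call a II$_1$ factor \textit{freely indecomposable} if it is not a free product of two diffuse subalgebras. Combining Theorem \ref{thmA} with \cite{OAI26}, we obtain the following for the amplifications $M^t$ of $M$.

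\begin{cor}\label{corB}
The factors $M^t$, $t>0$, are non-amenable, freely indecomposable and pairwise non-isomorphic. If $2\leq n\leq\infty$ and $B\subset L\F_n$ is a diffuse subalgebra with a diffuse free complement, then for every $t>0$ it has a free complement isomorphic to $M^t$.
\end{cor}

This applies to the generator MASAs and to the MASAs in $(a)$ and $(b)$. For instance, $L\mathbb{Z}*M\cong L\F_2$. The same factors can be inserted into any free product without changing it.

\begin{cor}\label{corC}
For all $k\geq2$ and $t_1,\dots,t_k>0$ we have $M^{t_1}*\cdots*M^{t_k}\cong L\F_2$. For all diffuse tracial von Neumann algebras $P_1,P_2$ and all $t>0$ we have $P_1*P_2\cong P_1*P_2*M^t$.
\end{cor}

So a free product of non-amenable, freely indecomposable II$_1$ factors determines neither the factors nor their number.

\section{Eliminating Free Generators}

Throughout this section and the next, $G$ is the group of finitely supported permutations of $\mathbb{N}$. It is locally finite and ICC. Let $d_j=8$ if $j\in\{1,2,4,8,\dots\}$ and $d_j=2$ otherwise. Fix cycles in $G$ of orders $d_1,d_2,\dots$ with disjoint supports, and let $E_j$ be the abelian group generated by the first $j-1$ of them. We identify a group with the canonical unitaries of its von Neumann algebra.

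A \textit{letter} is a symbol $u$ together with one of the groups $E_j$, called its \textit{level} and denoted $E_u$. For a countable group $H\supset G$ and a countable set $\U$ of letters, put
\[
H[\U]=\langle H,\U \mid ue=eu \text{ for } u\in\U,\ e\in E_u\rangle .
\]
This is a multiple HNN extension, and we use its normal form theorem \cite[IV.2]{LS77}. A word $h_0u_1^{\pm1}h_1\cdots u_k^{\pm1}h_k$ is \textit{reduced} if it has no subword $u^{\pm1}hu^{\mp1}$ with $h\in E_u$. Two reduced words represent the same element exactly when they differ by sliding elements of $E_u$ across letters $u^{\pm1}$.

For $\U_0\subset\U$, let $|g|_{\U_0}$ be the number of letters from $\U_0$ in a reduced word for $g$. For $z=\sum_g z_gg\in L(H[\U])$, put
\[
\|z\|_{\U_0}=\Big(\sum_g|z_g|^2\,|g|_{\U_0}\Big)^{1/2}\in[0,\infty].
\]
This quantity is lower semicontinuous for $\|\ \|_2$. If an injective homomorphism multiplies lengths by at most $\ell$, then it multiplies the corresponding quantities $\|z\|_{\U_0}$ by at most $\sqrt\ell$.

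For the rest of the section we fix a countable group $H\supset G$, levels $E\subset E'$ which are equal or consecutive, and an integer $R\geq2$. Put $d=[E':E]$. We also fix disjoint sets of letters:
\begin{itemize}
\item a set $\X$ of $q\geq1$ letters of level $E$;
\item a set $\Y$ of $p\geq d(q+1)$ letters of level $E'$;
\item a set $\Z=\{a,b\}$ of two letters of level $E'$.
\end{itemize}
The symbol $c$ stands for absolute constants, and $\lesssim$ for an inequality that holds up to a factor $cp^c$. Our goal is to replace the letters of $\X$ by words in $\Y\cup\Z$. We first need a supply of short free elements.

\begin{lemma}\label{spacers}
Let $\T$ be a finite non-empty set of letters of level $E$. There is an injective homomorphism $H[\T]\to H[\Z]$ which is the identity on $H$ and sends each letter to an element of $G[\Z]$ of length at most $c\log(2|\T|)$.
\end{lemma}
\begin{proof}
Choose $g\in G$ commuting with $E$, with $g^2=1$ and $gE'g\cap E'=E$. If $E'=E$, take $g=1$. Otherwise let $g$ exchange the support of the new cycle with a set disjoint from the support of $E'$.

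For two letters $t,t'$ of level $E$, consider $t\mapsto agaga$ and $t'\mapsto bgbgb$. The image of a reduced word can fail to be reduced only at a subword $t^{\pm1}ht^{\mp1}$ with $h\in E'\setminus E$, or at the analogous subword for $t'$. After one cancellation there, the two middle letters are separated by $ghg\notin E'$. So the middle letters all survive, and $H[\{t,t'\}]\to H[\Z]$ is injective.

Now let $\sigma$ run over the positive words of length $\lceil\log_2|\T|\rceil$ in $t,t'$. The elements $(\sigma t)t'(\sigma t)^{-1}$ are free. Sending the letters of $\T$ to distinct ones among them embeds $H[\T]=H*_E(E\times\F_{\T})$ into $H*_E(E\times\F_2)=H[\{t,t'\}]$.
\end{proof}

Take $\T=\{t_{x,r}:x\in\X,\ 1\leq r\leq pR+1\}$. By Lemma \ref{spacers} we have inclusions
\[
\Lambda_0=H[\X\cup\Y]\ \subset\ \Lambda=H[\X\cup\Y\cup\T]\ \subset\ \tilde\Lambda=H[\X\cup\Y\cup\Z].
\]
Let $y_1,\dots,y_{pR}$ be a sequence in which each letter of $\Y$ occurs $R$ times, and put
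\[
v_{x,r}=t_{x,1}\,y_1\,t_{x,2}\,y_2\cdots y_{r-1}\,t_{x,r},\qquad w_x=v_{x,pR+1}.
\]
All of these commute with $E$, and the substitution $t_{x,r}\mapsto v_{x,r}$ is triangular, hence an automorphism of $\Lambda$. We may therefore regard the $v_{x,r}$ as letters of level $E$:
\begin{equation}\label{basis}
\Lambda_1:=\langle\Lambda_0,\{w_x\}\rangle=\Lambda_0[\{w_x\}],\qquad \Lambda=\Lambda_1[\{v_{x,r}:r\leq pR\}].
\end{equation}
In particular, the homomorphism $f:\Lambda_0\to H[\Y\cup\T]$ which fixes $H[\Y]$ and sends $x$ to $w_x$ is injective. From now on $r$ ranges over $1,\dots,pR$.

The group $E$ is central in $\langle E',\{v_{x,r}\}\rangle$. The quotient $\Omega$ is the free product of $E'/E$ with the free group on the $v_{x,r}$. Let $\Pi\in\mathbb{R}\Omega$ be the average of $E'/E$, and define an $\X\times\Y$ matrix over $\mathbb{R}\Omega$ by
\[
J_{xy}=\sum_{r:\,y_r=y}v_{x,r}\Pi .
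\]
This is the derivative of the words $w_x$ in the letters $y$. Norms of such matrices are taken in the left regular representation. The next lemma holds although $J$ is as close to square as the weights $1/|E|$ and $1/|E'|$ allow.

\begin{lemma}\label{gap}
We have $R/(25q)\leq JJ^*\leq4pR$.
\end{lemma}
\begin{proof}
Let $P_{x,r}$ be the projection of $\ell^2\Omega$ onto the span of the reduced words beginning with $v_{x,r}$. These projections are pairwise orthogonal. For $\xi\in(\ell^2\Omega)^{\X}$, write $J^*\xi=\eta+\eta'$, where
\[
\eta_y=\sum_{x,\ r:\,y_r=y}\Pi v_{x,r}^{-1}(1-P_{x,r})\xi_x,\qquad
\eta'_y=\sum_{x,\ r:\,y_r=y}\Pi v_{x,r}^{-1}P_{x,r}\xi_x .
\]
The vector $v_{x,r}^{-1}(1-P_{x,r})\xi_x$ is supported on words beginning with $v_{x,r}^{-1}$. Hence these vectors and their translates under $E'/E$ are pairwise orthogonal, and
\[
\frac{pR-1}{d}\|\xi\|^2\ \leq\ \|\eta\|^2=\frac1d\sum_{x,r}\|(1-P_{x,r})\xi_x\|^2\ \leq\ pR\|\xi\|^2 .
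\]
Each $\eta'_y$ is a sum of $qR$ terms, so $\|\eta'\|^2\leq qR\sum_{x,r}\|P_{x,r}\xi_x\|^2\leq qR\|\xi\|^2$. This gives the upper bound. The lower bound follows because $(pR-1)/d\geq(q+\frac12)R$ and $\sqrt{q+\frac12}-\sqrt q\geq1/(5\sqrt q)$.
\end{proof}

Put $T=1-JJ^*/(4pR)$ and $\theta=1-1/(100p^2)$, so that $0\leq T\leq\theta$. For an integer $K\geq1$ let
\[
A=\frac1{4pR}\,J^*\sum_{k<K}T^k,\qquad\text{so that}\qquad JA=1-T^K,\quad \|A\|\lesssim R^{-1/2}.
\]
The constants in what follows do not depend on $K$.

If $\omega\in\mathbb{R}\Omega$ and $W$ is an element of an $L\Lambda$-bimodule which commutes with $E$, we write $\omega\cdot W=\sum_g\omega(g)\,gWg^{-1}$. Matrices act on tuples in the same way. Let $S_x\in W^*(x)$ be the self-adjoint element with spectrum $[-\pi,\pi]$ and $e^{iS_x}=x$. It has trace $0$.

The group $\tilde\Lambda$ is the semidirect product of $H[\Y\cup\Z]$ with the free group on the conjugates $gxg^{-1}$, which are indexed by the pairs $\mu=(x,gE)$ with $g\in H[\Y\cup\Z]$. So the algebras $W^*(gxg^{-1})$ are free, and we write $S_\mu=gS_xg^{-1}$. Voiculescu's inequality $\|\sum a_k\|\leq\max\|a_k\|+2(\sum\|a_k\|_2^2)^{1/2}$ for free elements of trace $0$ \cite{V86} gives
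\begin{equation}\label{voic}
\|(\omega\cdot S)_x\|\lesssim\|\omega\|
\end{equation}
for every matrix $\omega$ over $\mathbb{R}\Omega$ with at most $p$ rows and with columns indexed by $\X$. Set
\[
Z=(Z_y)_{y\in\Y}=A\cdot S .
\]
Each $Z_y$ is self-adjoint, commutes with $E'$, and has norm $\lesssim R^{-1/2}$.

Let $\tilde\PP\subset L\tilde\Lambda$ be the $*$-algebra generated by $H[\Y\cup\Z]$ and the $W^*(x)$, and let $\PP\subset L\Lambda$ be the one generated by $H[\Y\cup\T]$ and the $W^*(x)$. These are algebraic crossed products of algebraic free products. So homomorphisms and derivations can be prescribed on the generators, subject only to the commutation with the levels. Let $D$ be the derivation of $\tilde\PP$ which vanishes on $H[\Z]$ and on each $W^*(x)$ and satisfies $Dy=iZ_yy$.

\begin{lemma}\label{flow}
There is a one-parameter group $(\alpha_s)$ of trace preserving automorphisms of $L\tilde\Lambda$ with $\frac d{ds}\alpha_s(z)=\alpha_s(Dz)$ in norm for all $z\in\tilde\PP$. It fixes $H[\Z]$ and $\X$ pointwise and preserves $L\Lambda$.
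\end{lemma}
\begin{proof}
We first check that $\tau\circ D=0$. For $g\in H[\Y\cup\Z]$ we have $Dg=i\sum_\mu c_\mu(g)S_\mu\,g$, a finite sum with real coefficients which depend only on $gE$. The algebra $\tilde\PP$ is spanned by products $z=b_1\cdots b_k\,g$ with $b_l\in W^*(g_lx_lg_l^{-1})$. If $g\neq1$, then $\tau(Dz)=0$ by the crossed product structure. If $g=1$, then
\[
\tau(Dz)=\sum_\mu\frac d{ds}\Big|_{s=0}\tau\Big(\prod_le^{isc_\mu(g_l)S_\mu}\,b_l\,e^{-isc_\mu(g_l)S_\mu}\Big).
\]
Conjugating the members of a free family by unitaries from one fixed member leaves the family free. So each trace on the right is independent of $s$.

For unitaries $Y=(Y_y)$ commuting with $E'$, let $Z_y(Y)$ be obtained from $Z_y$ by substituting $Y$ for the letters of $\Y$. It is self-adjoint and commutes with $E'$. The equation
\begin{equation}\label{ode}
\dot Y_y=iZ_y(Y)Y_y,\qquad Y_y(0)=y,
\end{equation}
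is polynomial in $Y,Y^*$ and tangent to the unitary group. It therefore has a unique global solution, which is real analytic in norm and lies in $L\Lambda$. Substituting $Y(s)$ defines a $*$-homomorphism $\alpha_s:\tilde\PP\to L\tilde\Lambda$ with $\frac d{ds}\alpha_s=\alpha_sD$. The analytic function $\tau(\alpha_s(z))$ has derivatives $\tau(D^kz)=0$ at $0$, so it is constant. Hence $\alpha_s$ extends to a trace preserving endomorphism. Uniqueness in \eqref{ode} gives $\alpha_s\alpha_{s'}=\alpha_{s+s'}$.
\end{proof}

Let $\nu$ be the automorphism of $\tilde\Lambda$ which fixes $H[\Y\cup\Z]$ and sends $x$ to $x^{-1}w_x$. Define
\[
\Psi=\alpha_1\circ\nu\in\operatorname{Aut}(L\tilde\Lambda).
\]
To compare $\Psi$ with $f$ we use the following derivations. On $L\Lambda\,\bar\otimes\,L\Lambda^{\op}$, consider the bimodule structure $a\xi b=(a\otimes b)\xi$, and write $(a\otimes b)\#W=aWb$. For $u\in\Y\cup\T$ let $\Pi_u=|E_u|^{-1}\sum_{e\in E_u}e\otimes e^{-1}$. Let $\partial_u:\PP\to\PP\otimes\PP^{\op}$ be the derivation with $\partial_u(u)=\Pi_uu$ which vanishes on $H$, on the $W^*(x)$, and on the other letters. In a reduced word, the occurrences of $u^{\pm1}$ contribute orthogonal terms of squared norm $1/|E_u|$, and different group elements have orthogonal images. Therefore
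\begin{equation}\label{energy}
\|z\|_{\{u\}}^2=|E_u|\,\|\partial_uz\|_2^2 .
\end{equation}
Homomorphisms are applied to tensors leg by leg.

\begin{lemma}\label{close}
For $z\in\mathbb{C}\Lambda_0$ we have $\|\Psi(z)-f(z)\|_2\lesssim R^{-1/2}\|z\|_{\Y}+c_z\theta^K$, where $c_z$ does not depend on $K$.
\end{lemma}
\begin{proof}
Let $\nu_s:\mathbb{C}\Lambda_0\to L\Lambda_1$ be the homomorphism which fixes $H[\Y]$ and sends $x$ to $e^{-isS_x}w_x$. It preserves the trace. Indeed, by \eqref{basis} the trace of $L\Lambda_1$ vanishes on the words in the $w_x^{\pm1}$ with coefficients in $L\Lambda_0$ in which every coefficient between $w_x^{\pm1}$ and $w_x^{\mp1}$ is orthogonal to $LE$. The substitution $w_x\mapsto e^{-isS_x}w_x$ preserves this form, since $S_x$ commutes with $E$.

The path $\alpha_s\nu_s$ runs from $f$ to $\Psi$. Its derivative is $\alpha_s\delta_s$, where $\delta_s=D\nu_s+\dot\nu_s$ is a derivation along $\nu_s$ which vanishes on $H$. Since $Dw_x=i(J\cdot Z)_xw_x$ and $J\cdot Z=S-T^K\cdot S$, we have
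\[
\delta_s(y)=iZ_yy,\qquad\delta_s(x)=-ie^{-isS_x}(T^K\cdot S)_x\,w_x .
\]
By the Leibniz rule and \eqref{voic}, $\delta_s(z)$ is the sum of $i\sum_y\nu_s(\partial_yz)\#Z_y$ and a term of norm $\lesssim c_z\theta^K$. In view of \eqref{energy} and $\|Z_y\|_2\lesssim R^{-1/2}$, it suffices to prove that
\begin{equation}\label{bounded}
\|\zeta\#Z_y\|_2\leq|E'|^{1/2}\|\zeta\|_2\|Z_y\|_2\qquad\text{for all }\zeta\in L\Lambda_1\otimes L\Lambda_1^{\op}.
\end{equation}

The entries of $A$ are supported on elements of exponent sum $-1$ in the $v_{x,r}$. So $Z_y$ is supported on elements $gx^ng^{-1}$ with $n\neq0$ and $g\in\Omega\setminus(E'/E)$. Write $g=e_0v_1^{\pm1}e_1\cdots v_m^{\pm1}e_m$ in reduced form, with $m\geq1$, $e_l\in E'$, and the $v_l$ among the $v_{x,r}$. For $k,k'\in\Lambda_1$, the product $kgx^ng^{-1}k'$ is then a reduced word for the decomposition \eqref{basis}. The element it represents determines $x$, $n$, the letters $v_l^{\pm1}$, the cosets $e_1E,\dots,e_mE$, and the coset $ke_0E$. This leaves at most $|E'|$ possibilities for $k$, and each of them determines $g\in\Omega$ and $k'$. So the map $(k,gx^ng^{-1},k')\mapsto kgx^ng^{-1}k'$ is at most $|E'|$-to-one, and \eqref{bounded} follows.
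\end{proof}

It remains to show that the flow increases lengths by a factor that is independent of $R$. We begin with the derivative of the vector field. Put $\kappa_u=1$ for $u\in\Y$ and $\kappa_u=R^{-1/2}$ for $u\in\T$.

\begin{lemma}\label{field}
For $u\in\Y\cup\T$ and $y\in\Y$ we have $\|\partial_uZ_y\|\lesssim\kappa_u$ in operator norm.
\end{lemma}
\begin{proof}
We use two standard facts. First, $g\mapsto g\otimes g^{-1}$ is a multiple of the regular representation $\lambda$. Hence $\|\omega\cdot\xi\|\lesssim\|\omega\|\,\|\xi\|$ for tuples $\xi$ in $L\Lambda\,\bar\otimes\,L\Lambda^{\op}$ which commute with $E$ in the bimodule sense. Second, for group elements $g_k$ and operators $b_k$,
\begin{equation}\label{dom}
\Big\|\sum_kg_k\otimes b_k\Big\|\leq\max_k\|b_k\|\,\Big\|\sum_k\lambda(g_k)\Big\|,
\end{equation}
and likewise with the legs exchanged. The last norm can only increase when terms are added, and it is at most $2\sqrt R$ for $R$ free generators.

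Let $I_x$ be the set of prefixes of $w_x$ that are followed by the letter $u$. It consists of $R$ of the $v_{x,r}$ if $u\in\Y$, and of at most one element if $u\in\T$. So $\|\sum_{g\in I_x}\lambda(g)\|\leq2\sqrt R\,\kappa_u$. We have
\[
\partial_u(v_{x,r})v_{x,r}^{-1}=\xi_{x,r}:=\sum_{g\in I_x,\ g<v_{x,r}}g\Pi_ug^{-1},
\]
where $<$ means ``is a proper prefix of''. For $W=\omega\cdot S$ as in \eqref{voic}, the Leibniz rule gives
\[
\partial_u(J\cdot W)=J\cdot\partial_uW+\dot J[W],\qquad\partial_u(J^*\cdot W)=J^*\cdot\partial_uW+\dot J^*[W],
\]
where
\[
\dot J[W]_x=\sum_r\big[\xi_{x,r},\,v_{x,r}\Pi\cdot W_{y_r}\big],\qquad
\dot J^*[W]_y=-\Pi\cdot\sum_{x,\ r:\,y_r=y}v_{x,r}^{-1}[\xi_{x,r},W_x]\,v_{x,r}.
\]
We claim that both have norm $\lesssim\kappa_uR\|\omega\|$.

For $g\in I_x$ put $W^g=\sum_{r:\,g<v_{x,r}}v_{x,r}\Pi\cdot W_{y_r}$. By \eqref{voic}, $\|W^g\|\lesssim\sqrt R\|\omega\|$. Since
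\[
\dot J[W]_x=\sum_{g\in I_x}\big(g\otimes g^{-1}W^g-W^gg\otimes g^{-1}\big)\Pi_u ,
\]
the claim for $\dot J$ follows from \eqref{dom}. For $\dot J^*$, fix $x$ and $y$ and write $v$ for $v_{x,r}$. The sum over $r$ equals
\[
\sum_{r:\,y_r=y}\ \sum_{g\in I_x,\ g<v}\big(v^{-1}g\otimes g^{-1}W_xv-v^{-1}W_xg\otimes g^{-1}v\big)\Pi_u .
\]
By \eqref{dom}, its norm is at most $2\|W_x\|\,\|\sum_{r:\,y_r=y}\lambda(v_{x,r})\|\,\|\sum_{g\in I_x}\lambda(g)\|\lesssim\kappa_uR\|\omega\|$. This proves the claim.

It follows that $\partial_u(T\cdot W)=T\cdot\partial_uW+\dot T[W]$, where
\[
\dot T[W]=-\frac1{4pR}\big(J\cdot\dot J^*[W]+\dot J[J^*\cdot W]\big)
\]
has norm $\lesssim\kappa_u\sqrt R\|\omega\|$. As $\partial_uS=0$, we obtain
\[
\|\partial_u(T^k\cdot S)\|=\Big\|\sum_{l<k}T^{k-1-l}\cdot\dot T[T^l\cdot S]\Big\|\lesssim\kappa_u\sqrt R\,k\theta^{k-1}.
\]
Finally,
\[
\|\partial_uZ\|\leq\frac1{4pR}\sum_{k<K}\big\|J^*\cdot\partial_u(T^k\cdot S)+\dot J^*[T^k\cdot S]\big\|\lesssim\kappa_u\sum_{k\geq0}(k\theta^{k-1}+\theta^k)\lesssim\kappa_u.\qedhere
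\]
\end{proof}

\begin{lemma}\label{growth}
For $z\in\PP$ we have $\|\alpha_1(z)\|_{\Y\cup\T}\leq|E'|^{1/2}\exp(cp^c)\|z\|_{\Y\cup\T}$.
\end{lemma}
\begin{proof}
By \eqref{energy} the $\partial_u$ are closable. So the completion $\mathcal{C}$ of $\PP$ in the norm $\|z\|+\sum_u\|\partial_uz\|$ is a Banach $*$-algebra contained in $L\Lambda$, and \eqref{energy} holds on it. Equation \eqref{ode} has a local solution in $\mathcal{C}$, which agrees with $Y(s)$ by uniqueness. It can be continued as long as the numbers $m_u(s)=\max_y\|\partial_uY_y(s)\|$ stay bounded. While it exists, we have for $z\in\PP$
\begin{equation}\label{chain}
\partial_u\alpha_s(z)=1_{\T}(u)\,\alpha_s(\partial_uz)+\sum_y\alpha_s(\partial_yz)\#\big(\partial_u(Y_y)Y_y^*\big),
\end{equation}
because both sides are derivations along $\alpha_s$ which agree on the generators. Here $\#$ is multiplication in $L\Lambda\,\bar\otimes\,L\Lambda^{\op}$.

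Apply \eqref{chain} to $z=iZ_yy$, for which $\alpha_s(z)=\dot Y_y$. Lemma \ref{field} gives $\|\partial_u\dot Y_y\|\lesssim\kappa_u+m_u(s)$. Since $m_u(0)\leq\kappa_u$, Gronwall's inequality shows that the solution stays in $\mathcal{C}$ up to time $1$ and that $m_u(1)\leq\exp(cp^c)\kappa_u$. Now \eqref{chain} yields
\[
\|\partial_u\alpha_1(z)\|_2\leq\|\partial_uz\|_2+\exp(cp^c)\,\kappa_u\sum_y\|\partial_yz\|_2 .
\]
We have $\sum_u\kappa_u^2=p+q(pR+1)/R\lesssim1$. Squaring, summing over $u$ and using \eqref{energy} finishes the proof.
\end{proof}

We collect the results of this section, writing $\Psi_K$ for $\Psi$.

\begin{prop}\label{step}
Let $C=|E'|\log(2R)\exp(cp^c)$, for a suitable absolute constant $c$. There is an injective homomorphism $f:H[\X\cup\Y]\to H[\Y\cup\Z]$ which fixes $H[\Y]$ and sends each $x\in\X$ to an element of $G[\Y\cup\Z]$ of length at most $CR$. There are also trace preserving automorphisms $\Psi_K$, $K\geq1$, of $L(H[\X\cup\Y\cup\Z])$ which fix $LH$, such that for all $z\in L(H[\X\cup\Y])$:
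\begin{enumerate}
\item $\|f(z)\|_{\Y\cup\Z}$ and $\|\Psi_K(z)\|_{\Y\cup\Z}$ are at most $CR^{1/2}\|z\|_{\X\cup\Y}$;
\item $\limsup_{K\to\infty}\|\Psi_K(z)-f(z)\|_2\leq CR^{-1/2}\|z\|_{\Y}$.
\end{enumerate}
\end{prop}
\begin{proof}
The word $w_x$ has $2pR+1$ letters from $\Y\cup\T$. So for $g\in\Lambda_0$, both $|f(g)|_{\Y\cup\T}$ and $|\nu(g)|_{\Y\cup\T}$ are at most $(2pR+1)|g|_{\X\cup\Y}$. By Lemma \ref{spacers}, the inclusion $\Lambda\subset\tilde\Lambda$ multiplies lengths by a factor $\lesssim\log(2R)$. With Lemma \ref{growth}, this gives the bound on the length of $f(x)$, and it gives (1) for finitely supported $z$. For such $z$, (2) is Lemma \ref{close}. The general case follows by truncating the Fourier series of $z$, since $f$ and $\Psi_K$ are $\|\ \|_2$-isometric and $\|\ \|_{\Y\cup\Z}$ is lower semicontinuous.
\end{proof}

\section{A Freely Complemented Subfactor of Finite Entropy}

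In this section we iterate Proposition \ref{step}. We first record the effect of adjoining letters.

\begin{lemma}\label{letters}
Let $H\supset G$ be a countable ICC group, and let $\V$ be a countable set containing infinitely many letters of each level. Then $L(H[\V])\cong LH*L\F_\infty$.
\end{lemma}
\begin{proof}
Put $N=LH$. The algebra $L(H[\V])$ is the free product, amalgamated over $N$, of the algebras $N_j=N*_{LE_j}(LE_j\otimes L\F_\infty)$. So it suffices to find isomorphisms $N_j\cong N*L\F_\infty$ which fix $N$.

Extend the minimal projections of $LE_j$ to matrix units $(e_{kl})$ in $N$, and let $e=e_{11}$. The corner $eN_je$ is generated by $eNe$ and the algebras $e_{1k}(e_{kk}\otimes L\F_\infty)e_{k1}$. These are free. Indeed, for $z\in eNe$ the element $e_{k1}ze_{1l}$ is orthogonal to $LE_j$ if $k\neq l$ or $\tau(z)=0$, so alternating products of elements of trace $0$ are reduced words over $LE_j$. Thus $eN_je=eNe*L\F_\infty$. By \cite[Theorem 1.2]{D93} and the compression formula \cite{D94}, we also have $e(N*L\F_\infty)e=eNe*L\F_\infty$, with the natural copy of $eNe$. Tensoring with the matrix units gives the isomorphism.
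\end{proof}

Define integers $q_j$ and $\rho_j$ by
\[
q_1=1,\quad q_{j+1}=\tfrac12d_j(q_j+5),\qquad\rho_j=\rho_1+\dots+\rho_{j-1}+\lceil(3/2)^j\rceil .
\]
The choice of the $d_j$ gives $j^2\leq|E_j|/2^{j-1}\leq4j^2$. The numbers $b_j=2^{j-1}q_j/|E_j|$ satisfy $b_1=1$ and $b_{j+1}=b_j(1+5/q_j)$. Hence $q_j\geq j^2$, and so the $b_j$ are bounded. We conclude that
\begin{equation}\label{sizes}
q_j=O(j^2),\qquad q_j/|E_j|=O(2^{-j}),\qquad\rho_1+\dots+\rho_j=O(2^j).
\end{equation}

The construction proceeds in steps $k=1,2,\dots$. Before step $k$ we have a finite set $\A_k$ of \textit{active} letters and a disjoint set $\V_k$ of \textit{retired} letters. The set $\V_1$ contains infinitely many letters of each level, and $\A_{2j-1}$ consists of $2q_j+2$ letters of level $E_j$. At step $k$ we apply Proposition \ref{step} with $H=G[\V_k]$, with two new letters $\Z$, and with the following data.
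\begin{itemize}
\item If $k=2j-1$, take $E=E'=E_j$ and $R_k=2^{\rho_j}$. Split $\A_k=\X\sqcup\Y$ with $|\X|=q_j$ and $|\Y|=q_j+2$.
\item If $k=2j$, take $E=E_j$, $E'=E_{j+1}$ and $R_k=2$. Let $\X=\A_k$, which has $q_j+4$ elements, and let $\Y$ consist of $d_j(q_j+5)$ new letters.
\end{itemize}
In both cases put $\V_{k+1}=\V_k\cup\X$ and $\A_{k+1}=\Y\cup\Z$. Then $|\A_{2j+1}|=2q_{j+1}+2$, as required. Thus the odd steps nearly halve the number of active letters, and the even steps pass to the next level.

Let $C_k$ be the constant in Proposition \ref{step} at step $k$. By \eqref{sizes}, $\log C_k$ is bounded by a polynomial in $k$. Let $f_k$ be the restriction of $f$ to $G[\V_k\cup\A_k]$. It fixes $G[\V_k]$ and embeds $G[\A_k]$ into $G[\A_{k+1}]$. We define
\[
\Gamma=\varinjlim\,(G[\A_k],f_k).
\]
Every letter is eventually retired. If $\V$ is the set of all letters, then
\[
\varinjlim\,(G[\V_k\cup\A_k],f_k)=\Gamma[\V].
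\]
The group $\Gamma$ contains the non-abelian free group on $\A_1$. By the normal form theorem, an element of $G[\A_k]\setminus G$ has a finite centralizer in $G$. As $G$ is ICC, so is $\Gamma$.

\begin{lemma}\label{intertwine}
We have $L(\Gamma[\V])\cong L(G[\V])$.
\end{lemma}
\begin{proof}
Let $B_k=L(G[\V_k\cup\A_k])$. These algebras increase to $L(G[\V])$. At step $m$ we will choose one of the automorphisms $\Psi_K$ of $B_{m+1}$. We call it $\Psi^{(m)}$, and we let $\phi_m:B_m\to B_{m+1}$ be its restriction. For $k\leq m$ write $f_{k,m}=f_{m-1}\cdots f_k$ and $\phi_{k,m}=\phi_{m-1}\cdots\phi_k$.

Put $\gamma_m=C_mR_m^{1/2}$. Put $\varepsilon_m=C_mR_m^{-1/2}$ for odd $m$ and $\varepsilon_m=0$ for even $m$. By the definition of $\rho_j$, we have
\[
\varepsilon_{2j-1}\prod_{k<2j-1}\gamma_k\ \leq\ \exp(cj^c)\,2^{-\frac12(3/2)^j}.
\]
Hence the numbers $\eta_m=\varepsilon_m\prod_{k<m}\gamma_k$ are summable.

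Enumerate the pairs $(k,g)$ with $g\in G[\V_k\cup\A_k]$. At step $m$, consider the finitely many elements $z=f_{l,m}\phi_{k,l}(g)$, where $(k,g)$ is among the first $m$ pairs and $k\leq l\leq m$. By Proposition \ref{step}(1), $\|z\|_{\A_m}\leq\|g\|_{\A_k}\prod_{n<m}\gamma_n$. If $m$ is even, then the letters of $\Y$ are new and $\|z\|_{\Y}=0$. So by Proposition \ref{step}(2) we can choose $K$ such that all these elements satisfy
\begin{equation}\label{summable}
\|f_m(z)-\phi_m(z)\|_2\leq\eta_m\|g\|_{\A_k}+2^{-m}.
\end{equation}

Since $\Psi^{(m)}$ fixes $LG$, it extends to an automorphism of $L(G[\V])$ which fixes the letters outside $\V_{m+1}\cup\A_{m+1}$. The extension preserves $B_k$ for every $k>m$. Put $\beta_k=(\Psi^{(k-1)}\cdots\Psi^{(1)})^{-1}$. Then $\beta_k(B_k)=B_k$, and $\beta_{k+1}\phi_k=\beta_k$ on $B_k$. Consequently, for $z\in B_m$,
\[
\|\beta_{m+1}f_m(z)-\beta_m(z)\|_2=\|f_m(z)-\phi_m(z)\|_2 .
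\]
By \eqref{summable} with $l=k$, the limit $\Theta_k(z)=\lim_m\beta_mf_{k,m}(z)$ exists in $\|\ \|_2$ when $z\in B_k$ is a group element, and hence for all $z\in B_k$. The $\Theta_k$ are trace preserving $*$-homomorphisms with $\Theta_{k+1}f_k=\Theta_k$. They define an embedding $\Theta:L(\Gamma[\V])\to L(G[\V])$.

Finally, fix a pair $(k,g)$. For all large $l$, \eqref{summable} gives
\[
\|\Theta_l(\phi_{k,l}(g))-\beta_k(g)\|_2\leq\sum_{m\geq l}\big(\eta_m\|g\|_{\A_k}+2^{-m}\big),
\]
which tends to $0$ as $l\to\infty$. So the range of $\Theta$ contains $\beta_k(B_k)=B_k$ for every $k$, and $\Theta$ is onto.
\end{proof}

We now recall the definition of $h$ in the form we need \cite{H18}. Let $F\subset F'\subset\Gamma$ be finite sets, and let $\mathcal{O}$ be a neighborhood of the joint $*$-distribution of $F'$. Consider the $F'$-tuples of contractions in $M_N(\mathbb{C})$ whose $*$-distribution lies in $\mathcal{O}$, and restrict them to $F$. Let $K_\varepsilon(F,\mathcal{O},N)$ be the least number of $\|\ \|_2$-balls of radius $\varepsilon$ whose unitary conjugates cover these restrictions. Then
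\[
h(L\Gamma)=\sup_{F,\,\varepsilon}\ \inf_{F',\,\mathcal{O}}\ \limsup_{N\to\infty}\frac1{N^2}\log K_\varepsilon(F,\mathcal{O},N).
\]

\begin{lemma}\label{entropy}
We have $h(L\Gamma)<\infty$.
\end{lemma}
\begin{proof}
Fix $F$ and $0<\varepsilon<1$. We measure distances between tuples by the maximum over the coordinates. For large $j$, the elements of $F$ are words in $\A_{2j-1}$ and a finite subgroup $G_0\supset E_j$ of $G$. Step $k$ multiplies lengths by at most $C_kR_k$. So by \eqref{sizes} each of these words has at most $\ell_j$ letters, where
\[
\log\ell_j\leq c\,2^j+c_F
\]
and $c_F$ depends only on $F$. Take $F'=F\cup G_0\cup\A_{2j-1}$ and $\delta=\varepsilon/(4\ell_j)$.

Let $\pi_N$ be the $N$-dimensional representation of $G_0$ which is a multiple of the regular representation plus a trivial one of dimension less than $|G_0|$. For large $N$, the commutant $\mathcal{D}_N$ of $\pi_N(E_j)$ has complex dimension at most $2N^2/|E_j|$. By a volume comparison, its unit ball contains a $\delta$-net for the operator norm with at most $(3/\delta)^{4N^2/|E_j|}$ elements.

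Now let $\mathcal{O}$ be small and $N$ large. By the stability of finite dimensional algebras, any tuple with distribution in $\mathcal{O}$ has a unitary conjugate whose $G_0$-coordinates are as close as we wish to $\pi_N$. Its $\A_{2j-1}$-coordinates almost commute with $\pi_N(E_j)$. So they are as close as we wish to their conditional expectations onto $\mathcal{D}_N$, and hence within $2\delta$ of points of the net. The $F$-coordinates are then within $\varepsilon$ of the corresponding words in $\pi_N$ and these points. Therefore
\[
\limsup_{N\to\infty}\frac1{N^2}\log K_\varepsilon(F,\mathcal{O},N)\leq\frac{4(2q_j+2)}{|E_j|}\log\frac{12\ell_j}{\varepsilon}.
\]
By \eqref{sizes}, the limit superior of the right side as $j\to\infty$ is bounded by a constant which depends on neither $F$ nor $\varepsilon$.
\end{proof}

\begin{thrm}\label{main}
The non-amenable II$_1$ factor $M=L\Gamma$ satisfies $M*L\F_\infty\cong L\F_\infty$ and $0<h(M)<\infty$.
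\end{thrm}
\begin{proof}
By Lemmas \ref{letters} and \ref{intertwine},
\[
M*L\F_\infty\cong L(\Gamma[\V])\cong L(G[\V])\cong LG*L\F_\infty .
\]
The last algebra is $L\F_\infty$, because $LG$ is the hyperfinite II$_1$ factor \cite{D94}. Lemma \ref{entropy} gives $h(M)<\infty$. Every non-amenable von Neumann subalgebra of $L\F_2$ has positive $1$-bounded entropy, by \cite{H22} together with \cite{BeCa} or \cite{BoCo}. Since $M\subset L\F_\infty\subset L\F_2$, we get $h(M)>0$.
\end{proof}

This proves Theorem \ref{thmA}.

\section{Free Complements of Some Concrete MASAs}

In this section we use the theorem of \cite{OAI26} that $L\F_r\cong L\F_\infty$ for all $1<r\leq\infty$. The following lemma is a formal consequence of it. Let $D=L(\mathbb{Z}/4\mathbb{Z})$. Any two trace preserving embeddings of $D$ into a II$_1$ factor are unitarily conjugate, and every diffuse tracial von Neumann algebra contains a copy of $D$.

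\begin{lemma}\label{absorb}
\begin{enumerate}
\item If $P_1$ and $P_2$ are tracial von Neumann algebras containing copies of $D$, then $P_1*P_2\cong P_1*P_2*L\F_\infty$.
\item If $B$ and $Q$ are diffuse and $Q*L\F_\infty\cong L\F_\infty$, then there is a trace preserving isomorphism $B*Q\cong B*L\F_\infty$ which is the identity on $B$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $D_k\subset P_k$ be the copies of $D$. The two algebras in the statement have the form $P_1*_{D_1}N*_{D_2}P_2$, with $N=D_1*D_2$ and $N=D_1*D_2*L\F_\infty$ respectively. By \cite{D93} these two choices of $N$ are $L\F_{3/2}$ and $L\F_\infty$, so they are isomorphic II$_1$ factors. Replacing an embedding $D_k\subset N$ by a unitary conjugate does not change the isomorphism class of the amalgam, since one can conjugate $P_k$ by the same unitary. This proves (1).

(2) Fix a copy $D\subset B$. By (1) we have $D*Q\cong D*Q*L\F_\infty\cong D*L\F_\infty$, and this algebra is a II$_1$ factor. After composing with an inner automorphism, the isomorphism is the identity on $D$. Hence $B*_D(D*Q)\cong B*_D(D*L\F_\infty)$ by an isomorphism which fixes $B$.
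\end{proof}

For a II$_1$ factor $N$ and $t>0$ one has $(N*L\F_\infty)^t\cong N^t*L\F_\infty$ \cite{DR00}, and $(L\F_\infty)^t\cong L\F_\infty$ \cite{R92}. Theorem \ref{main} therefore gives
\begin{equation}\label{amplified}
M^t*L\F_\infty\cong L\F_\infty\qquad\text{for all }t>0 .
\end{equation}

\begin{proof}[Proof of Corollary \ref{corB}]
Non-amenability passes to amplifications. The amplification formula of \cite{HJKE} states that $h(M^t)=t^{-2}h(M)$. Since $0<h(M)<\infty$, the $M^t$ are pairwise non-isomorphic and none of them is $L\F_\infty$. If $M^t$ were a free product of two diffuse algebras, then Lemma \ref{absorb}(1) and \eqref{amplified} would give $M^t\cong M^t*L\F_\infty\cong L\F_\infty$. So $M^t$ is freely indecomposable.

Now let $L\F_n=B*Q$ with $B$ and $Q$ diffuse. Then $L\F_\infty\cong(B*Q)^{*\infty}$, and so $Q*L\F_\infty\cong L\F_\infty$. Applying Lemma \ref{absorb}(2) to $Q$ and to $M^t$, we get isomorphisms $B*M^t\cong B*L\F_\infty\cong B*Q$ which fix $B$. The image of $M^t$ is the required free complement.
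\end{proof}

\begin{proof}[Proof of Corollary \ref{corC}]
By Lemma \ref{absorb}(1) and \eqref{amplified},
\[
M^{t_1}*\cdots*M^{t_k}\cong M^{t_1}*\cdots*M^{t_k}*L\F_\infty\cong L\F_\infty\cong L\F_2 .
\]
In the same way, $P_1*P_2*M^t\cong P_1*P_2*M^t*L\F_\infty\cong P_1*P_2*L\F_\infty\cong P_1*P_2$.
\end{proof}

\begin{remark}
Let $B$ be a generator MASA of $L\F_n$, a reassembly of the generator MASAs as in \cite{BDH24}, or the commutator MASA of $L\F_2$ \cite{S26a}. The proof of Corollary \ref{corB} shows that the diffuse free complements of $B$ are, up to isomorphism, exactly the diffuse algebras $Q$ with $Q*L\F_\infty\cong L\F_\infty$. Among them, $h$ takes every value in $[0,\infty]$. The value $0$ is attained by the amenable algebras, the value $\infty$ by the free group factor, and each value in between by exactly one of the $M^t$. We do not know whether $h$ is a complete invariant for the II$_1$ factors in this class.
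\end{remark}

\end{document}
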